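\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.3in]{geometry}

\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\co}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bE}{\mathbb E}
\newcommand{\bV}{\mathbb V}
\newcommand{\bff}{\mathbf f}
\newcommand{\bz}{\mathbf z}
\newcommand{\fh}{\mathfrak h}
\newcommand{\Hecke}{\mathbf T}
\newcommand{\AJ}{\mathrm{AJ}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\adeg}{\widehat{\deg}\,}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{BigTheorem}{Theorem}
\newtheorem{BigCor}[BigTheorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
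\renewcommand{\labelenumi}{(\alph{enumi})}
\renewcommand{\theBigTheorem}{\Alph{BigTheorem}}

\begin{document}
\title{An Iwasawa theoretic Gross--Kudla formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a $p$-adic Gross--Zagier formula for triple products. For three Hida families of squarefree tame level, under an analogue of the Heegner hypothesis, the cyclotomic derivative of the four-variable balanced $p$-adic $L$-function is the height of the $\Lambda$-adic diagonal class. In weight two this gives the $p$-adic form of the conjecture of Gross and Kudla for $X_0(N)$. In all balanced weights it shows that a simple central zero forces the Bloch--Kato Selmer group to be nonzero.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

Let $p\ge5$ be a prime and $N$ a squarefree integer prime to $p$. Let $L/\Q_p$ be a finite extension, to be enlarged when necessary, with ring of integers $\co$. Perrin-Riou \cite{PR} expressed the cyclotomic derivative of a $p$-adic Rankin $L$-function as the $p$-adic height of a Heegner point, and Howard \cite{How} showed that her formula is a specialization of an identity between Iwasawa functions. Gross and Kudla \cite{GKu} conjectured a formula of Gross--Zagier type for the degree eight $L$-function of three modular forms, in which the Heegner point is replaced by the diagonal in the cube of a modular curve. We prove the analogues of the theorems of Perrin-Riou and Howard in this setting.

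Let $\bff_1,\bff_2,\bff_3$ be cuspidal Hida families of tame level $N$ whose characters are unramified outside $p$. They are normalized eigenforms for all Hecke operators, and need not be new at $N$. Put $\Gamma=1+p\Z_p$. The coefficients of $\bff_i$ lie in a normal domain $\mathbb I_i$ which is finite flat over $\Lambda=\co[[\Gamma]]$, and we set $\cR=\mathbb I_1\hat\otimes\mathbb I_2\hat\otimes\mathbb I_3$. Let $\psi_i:\Z_p^\times\to\mathbb I_i^\times$ be the character which specializes in weight $k$ to $a\mapsto a^{k-2}$ times the nebentypus. It is even, so we may fix $\omega:\Z_p^\times\to\cR^\times$ with $\omega^2=\psi_1\psi_2\psi_3$.

An arithmetic point $x$ of $\cR$, with weights of even sum, determines eigenforms $f=(f_1,f_2,f_3)$, their Galois representations $\rho_i$, and
$$
V=\rho_1\otimes\rho_2\otimes\rho_3\otimes\omega^{-1}(-1)\cong V^*(1).
$$
We call $x$ \emph{regular} if
\begin{enumerate}
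\item no $f_i$ is Steinberg at $p$, and if $f_i$ is old at $\ell\mid N$ then its Hecke polynomial at $\ell$ has distinct roots;
\item for each $\ell\mid N$, a Frobenius element at $\ell$ does not have the eigenvalue $1$ on $V$.
\end{enumerate}
In weight two the roots in (a) are always distinct \cite{CE}. Condition (b) plays the part of the Heegner hypothesis. It implies that all finite local root numbers are $+1$, and it is equivalent to this if the three forms are new at $N$. Define elements of $\cR$ by
$$
a_m=a_m(\bff_1)a_m(\bff_2)a_m(\bff_3),\qquad
\cE_N=\prod_{\ell\mid N}\prod_{k=1}^3\Big(1-\frac{\omega(\ell)\,a_\ell(\bff_k)}{\psi_k(\ell)\,a_\ell(\bff_i)a_\ell(\bff_j)}\Big),
$$
where $\{i,j,k\}=\{1,2,3\}$. Each fraction is the inverse of a Frobenius eigenvalue on $V$, so $\cE_N$ is nonzero at regular points.

Hsieh and Yamana \cite{HY} construct a $p$-adic $L$-function in the three weights and a cyclotomic variable $s$, which interpolates the critical values of the triple product $L$-function at balanced weights. We place the centre at $s=0$. In \S\ref{Lfunction} we recall their kernel function, and denote by
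$$
\cL(s)=\cL_0+\cL_1\cdot s+\cdots
$$
the coefficient of $\bff_1\otimes\bff_2\otimes\bff_3$ in it. If the families are new at $N$, then $\cL$ is their $p$-adic $L$-function up to an explicit unit. We shall see that $\cL_0=0$ near every regular point.

Suppose that the $f_i$ have weight two and level $M=Np^n$, with $n\ge1$. Let $\zeta$ be a primitive $M$-th root of unity and $F=\Q(\zeta)$. For $a\in(\Z/M)^\times$ let $S_a$ be the complete modular curve over $F$ classifying $(E,P_1,P_2,P_3)$, where the $P_i\in E[M]$ have sum zero and $e_M(P_1,P_2)=\zeta^a$. Let $\Delta_a$ be its push-forward to $X_1(M)^3$. These are the twisted diagonal cycles of Darmon and Rotger \cite{DR17}. Put
$$
\Delta=\sum_a\omega(a)\Delta_a,\qquad \Delta_f=e_f^t\Delta,
$$
where $e_f$ is the Hecke projector of $f$ and $t$ denotes transposition. Let $w$ be the Atkin--Lehner involution attached to $\zeta$, acting on all three factors.

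\begin{BigTheorem}\label{A}
At every regular point $x$ of weight $(2,2,2)$,
$$
a_M\,\cE_N\cdot\cL_1=2\,\langle\Delta_f,w\Delta_f\rangle_F,
$$
where $\langle\ ,\ \rangle_F$ is Nekov\'a\v r's cyclotomic $p$-adic height over $F$, normalized as in \S\ref{heights}.
\end{BigTheorem}

Now let $x$ be a regular point of any weight, and let $R$ be the local ring of $\cR$ at $x$. The representations $V$ are interpolated by a self-dual free $R$-module $\bV$ of rank eight. As $n$ varies the cycles $w\Delta$ define a class $\bz\in H^1(\Q,\bV)$ in the balanced Selmer group. It is the $\Lambda$-adic diagonal class of \cite{DR22,BSV}, for one choice of level structure at $N$. The class $\bz$ and the duality on $\bV$ are normalized in \S\ref{families}. Let $\fh$ be the $R$-valued height pairing.

\begin{BigTheorem}\label{B}
In $R$ one has
$$
a_N\,\cE_N\cdot\cL_1=2\varphi(Np)\cdot\fh(\bz,\bz).
$$
\end{BigTheorem}

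Let $g_i\in S_{k_i}(\Gamma_0(N_i))$ be $p$-ordinary newforms, with $N=\mathrm{lcm}(N_1,N_2,N_3)$. Assume that the weights are \emph{balanced}, meaning that each is less than the sum of the other two. Any stabilizations of the $g_i$ at $N$, together with the ordinary stabilizations at $p$, define a point $x$. We choose $\omega$ so that $V$ is a Tate twist of $\rho_1\otimes\rho_2\otimes\rho_3$. Regularity does not depend on the stabilizations. The following implication is predicted by the $p$-adic Beilinson--Bloch--Kato conjecture.

\begin{BigCor}\label{C}
Suppose that $x$ is regular. If the cyclotomic $p$-adic $L$-function of $g_1\times g_2\times g_3$ constructed in \cite{HY} has a simple zero at the centre, then $H^1_f(\Q,V)\ne0$. More precisely, for some stabilization the specialization $\bz_x$ is a nonzero element of this group.
\end{BigCor}

For three semistable elliptic curves with good ordinary reduction at $p$, regularity says that $a_\ell(E_1)a_\ell(E_2)a_\ell(E_3)=-1$ when $\ell$ divides all three conductors, and that $a_\ell(E_i)\ne a_\ell(E_j)a_\ell(E_k)$ when $\ell$ divides only the conductor of $E_k$.

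In the original situation of Gross and Kudla the formula takes the following shape. Let $\alpha_i$ be the unit root and $\beta_i$ the other root of the Hecke polynomial of $g_i$ at $p$.

\begin{BigCor}\label{D}
Suppose that the $g_i$ are $p$-ordinary newforms of weight two on $\Gamma_0(N)$, and that $a_\ell(g_1)a_\ell(g_2)a_\ell(g_3)=-1$ for each of the $\nu$ primes $\ell\mid N$. Let $D_g$ be the $(g_1,g_2,g_3)$-component of the Gross--Schoen diagonal cycle \cite{GS} on $X_0(N)^3$. Then
$$
\cL_1(x)=(-1)^\nu2^{2-\nu}\,
\frac{\big(1-\frac{\beta_1\beta_2\beta_3}{p^2}\big)^2\prod_k\big(1-\frac{\beta_i\beta_j\alpha_k}{p^2}\big)^2}
{\prod_i(1-\alpha_i^{-2})(1-p\alpha_i^{-2})}\cdot\langle D_g,D_g\rangle_\Q.
$$
\end{BigCor}

\begin{Rem}
We do not treat root number $-1$ at finite primes, where Shimura curves are needed, nor tame levels which are not squarefree. We also do not prove that the two sides of Theorem \ref{B} are nonzero. This is the counterpart of the nonvanishing of the $\Lambda$-adic regulator, which is left open in \cite{How}.
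\end{Rem}

The formulas of \cite{PR,How} have been extended to higher weight by Nekov\'a\v r \cite{Nek95}, and to Shimura curves, nonsplit primes and Hida families by Disegni \cite{Dis17,Dis22,Dis23}; see also \cite{BN}. Beyond Heegner cycles there are the $p$-adic height formulas of Disegni--Liu \cite{DL} and Disegni--Zhang \cite{DZ}. These concern unitary groups, in minimal weight and for representations unramified at $p$. For triple products, the archimedean conjecture was proved in weight two under ramification hypotheses by Yuan, Zhang and Zhang \cite{YZZ}; see \cite{BS} for a discussion of higher weight. The $p$-adic formulas of \cite{DR14,DR22,BSV} are of a different kind: they express \emph{values} of \emph{unbalanced} $p$-adic $L$-functions by logarithms of diagonal classes. The derivatives computed in \cite{HY} are those at trivial zeros. We know of no earlier formula relating the derivative of the balanced $p$-adic $L$-function to the height of a diagonal cycle.

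\subsection{Plan of the proof}

As in \cite{PR,How}, we compare the Fourier coefficients of an analytic kernel with a sum of local heights. The coefficients of the kernel of \cite{HY} are sums over ternary quadratic forms whose diagonal coefficients are divisible by $p$ and whose cross terms are prime to $p$. In \S\ref{Lfunction} we impose the same condition at $N$, at the cost of the factor $\cE_N$. In \S\ref{good} we show that exactly these forms index the intersections of $\Delta$ with the Hecke translates of $w\Delta$. All of them are nondegenerate, so no improper intersections occur, much as with the regular test functions of \cite{YZZ}. The results of Gross--Keating and Kudla then identify the derivative of the kernel with the sum of the local heights away from $Np$.

The main difficulty is to remove the local heights above $Np$. At $p$, Perrin-Riou and Howard use the fact that suitable Hecke translates of a Heegner point are norms from a ramified tower of ring class fields. No such tower is available here. We use instead the position of the cycles. A point of $w\Delta$ has at least two coordinates near the locus where the level structure is multiplicative, while a point of $\Delta$ has at most one. The local height is therefore the integral over one cycle of a cohomology class on a compact analytic set $C$ which misses the other, and $U_p$ contracts $C$ towards a product of ordinary loci. In \S\ref{ordinary} we compute the Galois action on the part of the $p$-adic \'etale cohomology of such products where $U_p$ is invertible. In \S\ref{bad} we deduce that the class dies under high powers of $U_p$. The same argument works at the primes dividing $N$.

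The link between the ordinary filtration and Igusa curves goes back to Mazur and Wiles \cite{MW}. The use of regions contracted by $U_p$ is borrowed from the theory of overconvergent forms \cite{Buz,BP}.

\subsection{Notation and conventions}

Frobenius elements are arithmetic, and $\chi$ is the $p$-adic cyclotomic character, through which characters of $\Z_p^\times$ are viewed as Galois characters. Thus $\det\rho_i=\psi_i\chi$. For each prime $v\mid Np$, the restriction of $\rho_i$ to $G_v=\Gal(\bar\Q_v/\Q_v)$ has an unramified quotient on which Frobenius acts by $a_v(f_i)$. At $v=p$ let $\rho_i^+$ be the kernel of this quotient. Let $V_p^+\subset V$ be the four-dimensional subspace spanned by the tensors with at least two factors in the $\rho_i^+$, and put $V_v^+=0$ for $v\neq p$.

At a regular point the characters occurring in $V|_{G_p}$ are potentially crystalline of weight $-1$. Together with (b) and purity, this shows that
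\begin{equation}\label{notate}
\text{for no prime $v$ is $L$ or $L(1)$ a subquotient of $V|_{G_v}$.}
\end{equation}
We write $\gamma:\Z_p^\times\to\Gamma$ for the projection. A bar denotes base change to a (completed) algebraic closure. Analytic spaces and their \'etale cohomology are those of Berkovich \cite{Ber93}. The cohomology of a compact subset is that of its germ, that is, the direct limit over its open neighbourhoods. For an analytic domain this agrees with the cohomology of the domain itself.

\section{Preliminaries on diagonal cycles}\label{prelim}

Until \S\ref{fin}, except in \S\ref{Lfunction} and \S\ref{mixed}, we fix a regular point of weight $(2,2,2)$ and level $M=Np^n$. The characters $\psi_i$ and $\omega$ are then Dirichlet characters modulo $M$.

\subsection{Correspondences}\label{corr}

Let $X$ be the complete modular curve over $\Q$ classifying pairs $(E,\mu_M\hookrightarrow E)$, and let $Y=X^3$. Over $F$ we identify such a pair with $(E,P)$, where $P$ is the image of $\zeta$. Write $e_M(P,P')=\zeta^{[P,P']}$. We have the correspondences
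$$
\langle d\rangle(E,P)=(E,dP),\qquad
T_m(E,P)=\sum_{\substack{|H|=m\\ H\cap\langle P\rangle=0}}(E/H,P),\qquad
w(E,P)=(E/\langle P\rangle,P'),
$$
where $[P,P']=1$. They act on cycles by push-forward. Their action on cohomology by pull-back is marked with a star, and on cusp forms it is the usual one. One has $w^2=1$, and $wT^tw=T$ for $T=T_m$ or $\langle d\rangle$. The correspondence $J(m,d)=\langle d\rangle^{-1}T_mw$ classifies isogenies $u:E\to E'$ between pairs $(E,P)$, $(E',P')$ such that
\begin{equation}\label{J}
\deg u=mM,\qquad u(Z)=d\,[P,Z]\,P'\quad\text{for all }Z\in E[M].
\end{equation}

Let $\Hecke$ be the commutative $\co$-algebra generated by the $T_m$ and $\langle d\rangle$ on each factor of $Y$, subject to the usual relations. Let $\lambda:\Hecke\to\co$ be the system of eigenvalues of $f$. For $m=(m_1,m_2,m_3)$ put $T_m=T_{m_1}\otimes T_{m_2}\otimes T_{m_3}$. For $v\mid M$ let $U_{v,i}$ be $T_v$ on the $i$-th factor, and $U_v=U_{v,1}U_{v,2}U_{v,3}$. Put
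$$
e_\psi=\bigotimes_i\frac1{\varphi(M)}\sum_d\psi_i(d)\langle d\rangle^{-1}.
$$
Choose an $\co$-linear combination $\tau_i$ of Hecke and diamond operators prime to $M$ such that $\tau_i^*$ is a nonzero multiple of the projector of $H^*(\bar X,L)$ onto the subspace where these operators act as on $f_i$. That subspace lies in $H^1$ and is a sum of copies of $\rho_i(-1)$. We put $\tau=\tau_1\otimes\tau_2\otimes\tau_3$ and arrange that $e_\psi\tau=\tau$. By regularity, the generalized eigenspace of $f_i$ among cusp forms of level $M$ is a line. Hence some $e_f\in\Hecke\otimes L$ acts on $H^*(\bar Y,L)$ as the projector onto the $\lambda$-eigenspace.

An automorphism $\sigma_c$ with $\sigma_c\zeta=\zeta^c$ takes $(E,P)$ to $(E^{\sigma_c},c^{-1}P^{\sigma_c})$. Therefore
\begin{equation}\label{galois}
\sigma_c\Delta_a=\Delta_{a/c},\qquad \sigma_c(w)=\langle c\rangle^{-1}w,\qquad \langle c\rangle\Delta_a=\Delta_{ac^2},
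\end{equation}
where $\langle c\rangle$ acts on all three factors. In particular $\Gal(F/\Q)$ acts on $\Delta$ through $\omega$, and on $e_\psi w\Delta$ through $\omega^{-1}$.

\subsection{The position of the cycles}

Fix a prime $v\mid M$. A subgroup of order $v$ of an elliptic curve over a $v$-adic field has a degree in $[0,1]$, which is $0$ for \'etale and $1$ for multiplicative reduction of the subgroup. We use the following facts from the theory of the canonical subgroup \cite[\S3]{Buz}, \cite{Far}. Degree does not decrease under a homomorphism which is generically an isomorphism, and $\deg(E[v]/H)=1-\deg H$. At most one subgroup of order $v$ has degree greater than $1/(v+1)$. If $H$ is such a subgroup and $H'\neq H$ also has order $v$, then the image of $H$ in $E/H'$ has degree $1-(1-\deg H)/v$.

The degree of the subgroup of order $v$ of $\langle P\rangle$ is a continuous function $\deg$ on $X_{\Q_v}^{\mathrm{an}}$. Let $W=\{\deg\ge2/3\}$, and let $W_0\subset W$ be the locus where the whole $v$-primary part of $\langle P\rangle$ is multiplicative. For $W'\subset X^{\mathrm{an}}_{\Q_v}$ let $C(W')\subset Y_{\Q_v}^{\mathrm{an}}$ be the set of points with at least two coordinates in $W'$. Put $C=C(W)$ and $C_0=C(W_0)$.

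\begin{Lem}\label{position}
\begin{enumerate}
\item The sets $C(T_v^rW)$, $r\geq0$, are compact and stable under $\Hecke$, and they decrease to $C_0$.
\item The supports of $\Delta_a$ and of $\tau^t\Delta$ do not meet $C$.
\item For every $T\in\Hecke$, the support of $Tw\Delta_a$ lies in $C$.
\end{enumerate}
\end{Lem}

\begin{proof}
Operators prime to $v$ preserve $\deg$, and on $W$ the operator $T_v$ divides $1-\deg$ by $v$. Moreover $T_v^n$ takes $\{\deg=1\}$ into $W_0$, and $T_vW_0=W_0$. By compactness $\bigcap_rT_v^rW=W_0$, which gives (a).

At a point of $S_a$ the subgroups $H_i\subset\langle P_i\rangle$ of order $v$ are distinct, so at least two of them have degree at most $1/(v+1)\le1/3$. This gives (b). The subgroup of order $v$ attached to $w(E,P_i)$ is the image of $E[v]/H_i$, so it has degree at least $1-\deg H_i$. This gives (c). The assertions extend to the cusps by continuity.
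\end{proof}

\section{The triple product $p$-adic $L$-function}\label{Lfunction}

Write a positive definite integral ternary quadratic form as
$$
Q=\sum_im_iy_i^2+\sum_kb_ky_iy_j,\qquad
\mathrm{disc}\,Q=4m_1m_2m_3+b_1b_2b_3-\sum_im_ib_i^2.
$$
Its Siegel series at a prime $l$ is $(1-l^{-z})(1-l^{2-2z})F_{Q,l}(l^{-z})$ for a polynomial $F_{Q,l}$ with integer coefficients. This polynomial has constant term $1$ and degree $\ord_l\mathrm{disc}\,Q$. It is unchanged under $\mathrm{GL}_3(\Z_l)$ and under scaling of $Q$ by $\Z_l^\times$. By its functional equation \cite{Kat}, $F_{Q,l}(l^{-2})=0$ if $Q$ is anisotropic at $l$. Put
$$
\xi(Q)=\prod_k\omega\psi_k^{-1}(b_k),\qquad
c(Q,s)=\xi(Q)\,\gamma(b_1b_2b_3)^s\prod_{l\nmid Np}F_{Q,l}\big(l^{-2}\gamma(l)^{-2s}\big),
$$
$$
\cG(s)=\sum_{p\mid m_i,\ p\nmid b_k}c(Q,s)\,q_1^{m_1}q_2^{m_2}q_3^{m_3}.
$$
The coefficients of $\cG$ belong to $\cR[[\Gamma]]$. Hecke operators act on series in $q_1,q_2,q_3$ by the usual formulas, with character $\psi_i$ in the variable $q_i$.

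\begin{Thm}[Hsieh--Yamana]\label{HYthm}
The limit $e^\ord\cG=\lim_jU_p^{j!}\cG$ exists. In each variable $q_i$ it is an ordinary $\Lambda$-adic cusp form of tame level $N$. For primitive families of conductors $N_i$ with least common multiple $N$, take the trace of $e^\ord\cG$ to level $(N_1,N_2,N_3)$. The coefficient of the product of the three families in this trace is their balanced $p$-adic $L$-function, multiplied by an explicit unit of $\cR[[\Gamma]]$.
\end{Thm}

This is \cite[Theorem A and \S\S6--7]{HY}. Our $\cG$ is the series $\cG^{(a)}_{\underline\chi}$ of the introduction of that paper, where the ordinary projector is suppressed from the notation. Its three weight characters are our $a\mapsto a^2\psi_i(a)$, and its fourth character is our $a\mapsto a^2\omega(a)\gamma(a)^s$.

We define $\cL(s)$ to be the coefficient of $\bff=\bff_1\otimes\bff_2\otimes\bff_3$ in $e^\ord\cG$. The ordinary Hecke algebras are \'etale over $\Lambda$ at a regular point, so $\cL$ has no pole there. Let $\cG^\flat$ be the part of $\cG$ indexed by the set $\Xi$ of forms with $Np\mid m_i$ for all $i$ and $(b_1b_2b_3,Np)=1$. Put $G=\frac{d}{ds}\cG^\flat|_{s=0}$.

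\begin{Prop}\label{depletion}
Near a regular point $\cL_0=0$. The series $e^\ord U_N^2G$ is an ordinary $\Lambda$-adic cusp form in each variable, in which $\bff$ has coefficient $a_N^2\cE_N\cL_1$.
\end{Prop}

\begin{proof}
Let $\ell\mid N$. Multiply $Q$ by $\ell$ and replace $y_k$ by $y_k/\ell$. This operation multiplies $m_i,m_j,b_k$ by $\ell$, divides $m_k$ by $\ell$, and fixes $b_i,b_j$. It does not change $F_{Q,l}$ for $l\ne\ell$, so it multiplies $c(Q,s)$ by $c_{\ell,k}=\omega\psi_k^{-1}(\ell)\gamma(\ell)^s$. Hence for $I\subset\{1,2,3\}$, the part of $U_\ell^2\cG$ coming from forms with $\ell\mid b_k$ for all $k\in I$ is
$$
\prod_{k\in I}c_{\ell,k}U_{\ell,k}\prod_{k\notin I}U_{\ell,i}U_{\ell,j}\cdot\cG.
$$
Inclusion and exclusion at every $\ell\mid N$ gives
$$
U_N^2\cG^\flat=\prod_{\ell\mid N}\prod_k\big(U_{\ell,i}U_{\ell,j}-c_{\ell,k}U_{\ell,k}\big)\cdot\cG.
$$
So $e^\ord U_N^2\cG^\flat$ is a $\Lambda$-adic cusp form in which $\bff$ has coefficient $a_N^2\cE_N(s)\cL(s)$, for a function $\cE_N(s)$ with $\cE_N(0)=\cE_N$.

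If $Q\in\Xi$ then $\mathrm{disc}\,Q\equiv b_1b_2b_3\pmod{Np}$ is prime to $Np$. A definite ternary form is anisotropic at some prime, and that prime divides its discriminant. Thus $c(Q,0)=0$, and $\cG^\flat(0)=0$. Both claims follow.
\end{proof}

\section{Heights of cycles}\label{heights}

\subsection{Mixed extensions}\label{mixed}

We recall the construction of \cite[\S\S4--7]{Nek93}. Let $(R,H)$ be either $L$ and a sum of copies of $V$, or the pair $(R,\bV)$ of Theorem \ref{B}. In the second case cohomology means the localization of the continuous cohomology of a lattice. Let $S$ be the set of primes dividing $Np$. The Selmer group of $H$ consists of the classes in $H^1(G_{\Q,S},H)$ which come locally from $H^1(\Q_v,H_v^+)$. That of $H^*(1)$ is defined with the annihilators of the $H_v^+$. By (\ref{notate}) the local cohomology vanishes for $v\ne p$, so only the condition at $p$ matters.

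The cup product of Selmer classes $z$ for $H$ and $z'$ for $H^*(1)$ is locally zero, and hence is zero in $H^2(G_{\Q,S},R(1))$. So there is a Galois module $\bE$ with successive graded pieces $R(1),H,R$, whose quotient $\bE_z=\bE/R(1)$ has class $z$, and whose submodule with pieces $R(1),H$ has class $z'$. By (\ref{notate}), for each $v$ there is a unique $G_v$-stable subextension
$$
0\to H_v^+\to\bE_v^+\to R\to0
$$
of $\bE_z$. The inverse image of $\bE_v^+$ in $\bE$ is an extension of $\bE_v^+$ by $R(1)$. It splits uniquely over $H_v^+$, so it is the pull-back of a unique class $c_v\in\mathrm{Ext}^1_{G_v}(R,R(1))=H^1(\Q_v,R(1))$. The height is
$$
\fh(z,z')=\pm\sum_v\mathrm{inv}_v(\log_p\chi\cup c_v).
$$
By reciprocity it does not depend on $\bE$, which may be allowed to ramify at further primes. The construction visibly commutes with specialization of $R$. The universal sign is fixed by (\ref{goodprime}) below. The same definition applies over $F$, and restriction to $F$ multiplies heights by $[F:\Q]$.

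For $V$ of balanced weight, the Hodge--Tate weights of $V_p^+$ are positive and those of $V/V_p^+$ are not. As the Frobenius eigenvalues have weight $-1$, the image of $H^1(\Q_p,V_p^+)$ is $H^1_f(\Q_p,V)=H^1_g(\Q_p,V)$. The Selmer group is then $H^1_f(\Q,V)$.

\subsection{Local symbols}

Write $\co^\dagger=\co(2)\otimes\omega^{-1}$ and $L^\dagger=\co^\dagger\otimes L$. Take $H=\tau^*H^3(\bar Y,L^\dagger)$, which is a sum of copies of $V$. Consider cycles
\begin{equation}\label{AB}
A=\tau^t\Delta,\qquad B=\tau Tw\Delta\quad(T\in\Hecke).
\end{equation}
They are homologically trivial, and their supports are defined over $\Q$ and are disjoint by Lemma \ref{position}. By (\ref{galois}) their Abel--Jacobi classes descend to $H^1(\Q,H)$ and $H^1(\Q,H^*(1))$. They are Selmer classes, since Abel--Jacobi classes lie in $H^1_g$ at $p$ \cite{NN}. Let $\langle A,B\rangle_F$ be their height over $F$.

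Put $Y^\circ=Y-|A|$. The extension $\bE_z$ attached to $A$ is a submodule of $H^3(\bar Y^\circ,L^\dagger)$. A subquotient of the relative cohomology $H^3(\bar Y^\circ,|B|;L^\dagger)$ provides a mixed extension $\bE$ \cite[\S5]{Nek93}. Its class in $\mathrm{Ext}^1(\bE_z,L(1))$ is the restriction to $\bE_z$ of the Abel--Jacobi class of $B$ in the compactly supported cohomology of $Y^\circ$. This choice of $\bE$ gives a decomposition $\langle A,B\rangle_F=\sum_v\langle A,B\rangle_v$ over the rational primes.

At a prime of good reduction different from $p$, the local symbol is an intersection number; see \cite{Sch}, \cite[II.2]{Nek95} and \cite[Appendix A]{DL}. That is,
\begin{equation}\label{goodprime}
\sum_{v\nmid M}\langle A,B\rangle_v=I(A,B):=\sum_{\mathfrak l\nmid M}(A\cdot B)_{\mathfrak l}\,\log_p\mathbf N\mathfrak l.
\end{equation}
Here $\mathfrak l$ runs over primes of $F$, and $(A\cdot B)_{\mathfrak l}$ is the intersection number of the Zariski closures in the smooth proper model of $Y$ over $\Z[\zeta,1/M]$.

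At the remaining primes we use another description. Let $v\mid M$, and fix a completion $F_v$ of $F$ above $v$. For $y\in H^4(Y^\circ_{\Q_v},\co^\dagger)$ and a complete curve $Z\subset Y^\circ_{F_v}$, let $\int_Zy\in\co$ be the trace of the pull-back of $y$ to the normalization of $Z$. Extend this linearly to cycles.

\begin{Lem}\label{integral}
There are a $G_v$-stable submodule $\bE^+_\co\subset H^3(\bar Y^\circ,\co^\dagger)$ which is a lattice in $\bE_v^+$, a class $y\in H^4(Y^\circ_{\Q_v},\co^\dagger)$, and a constant $c\in L^\times$, all independent of $B$, such that
\begin{enumerate}
\item $y$ vanishes on $\bar Y^\circ$, and its image in $H^1(\Q_v,H^3(\bar Y^\circ,\co^\dagger))$ comes from $H^1(\Q_v,\bE_\co^+)$;
\item $\langle A,B\rangle_v=c\int_By$ for every $B$ as in (\ref{AB}).
\end{enumerate}
\end{Lem}

\begin{proof}
The module $\bE_v^+$ depends only on $A$. By (\ref{notate}) we have $H^2(\Q_v,H_v^+)=0$, so $\log_p\chi\in H^1(\Q_v,L)$ lifts to a class $y_1\in H^1(\Q_v,\bE_v^+)$. The class of $B$ in $\mathrm{Ext}^1(\bE_v^+,L(1))$ is the pull-back of $c_v$. Hence its Tate pairing with $y_1$ is $\pm\mathrm{inv}_v(\log_p\chi\cup c_v)$.

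Choose a stable lattice $\bE_\co^+$ inside the integral cohomology, and a nonzero multiple of $y_1$ which comes from it. As $G_v$ has cohomological dimension two, the Hochschild--Serre spectral sequence lifts this multiple to a class $y$ satisfying (a). Now $\int_By$ is the trace, over $F_v$, of the cup product of $y$ with the compactly supported cycle class of $B$. Both classes are geometrically trivial. The spectral sequence is multiplicative, so this trace is a fixed nonzero multiple of the Tate pairing above.
\end{proof}

\section{Intersections away from $Np$}\label{good}

For a positive definite ternary form $Q$, let $\cZ(Q)$ be the stack over $\Z$ classifying $(E,E',u_1,u_2,u_3)$, where the $u_i:E\to E'$ are homomorphisms of elliptic curves with $\deg(\sum y_iu_i)=Q(y)$. It has dimension zero and lies over primes at which $Q$ is anisotropic. Put
$$
n_l(Q)=\sum_{z\in\cZ(Q)(\bar{\mathbf F}_l)}\frac{\mathrm{length}(\hat\co_z)}{|\mathrm{Aut}(z)|},\qquad
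\adeg\cZ(Q)=\sum_ln_l(Q)\log_pl.
$$

\begin{Thm}[Gross--Keating, Kudla, Rapoport--Wedhorn]\label{GKe}
For every prime $l$,
$$
n_l(Q)=-l^{-2}F'_{Q,l}(l^{-2})\prod_{l'\ne l}F_{Q,l'}(l'^{-2}).
$$
\end{Thm}

The left side was computed in \cite{GKe}. That $\sum n_l(Q)\log l$ is a fixed multiple of the $Q$-th coefficient of the central derivative of the Siegel Eisenstein series of genus three and weight two is \cite[Theorem 1.1]{RW}, following \cite{Kud}. This is the displayed identity up to a constant independent of $Q$. To see that the constant is $1$, take all $m_i$ and $b_k$ equal to $1$. Then $\mathrm{disc}\,Q=2$ and $F_{Q,2}(Z)=1-4Z$, so the right side is $1$ for $l=2$. The Hurwitz order represents $Q$ in $24\cdot8\cdot3=24^2$ ways and has $24$ units, and the lengths are $1$. So the left side is also $1$.

Differentiating $c(Q,s)$ and using Theorem \ref{GKe}, we obtain
\begin{equation}\label{G}
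G=2\sum_{Q\in\Xi}\xi(Q)\,\adeg\cZ(Q)\,q_1^{m_1}q_2^{m_2}q_3^{m_3}.
\end{equation}
We also write $G$ for its specialization at our point, and $\mathbf a(\cdot)$ for the coefficient of $q_1q_2q_3$ in a series.

\begin{Prop}\label{intersection}
For every $T\in\Hecke$ one has $2I(\Delta,e_\psi Tw\Delta)=\mathbf a(U_MTG)$.
\end{Prop}

\begin{proof}
By linearity we may take $T=T_m$. By (\ref{G}) we must show that
\begin{equation}\label{goal}
I(\Delta,e_\psi T_mw\Delta)=\sum_Q\xi(Q)\,\adeg\cZ(Q),
\end{equation}
where $Q$ runs over the forms in $\Xi$ with diagonal $Mm$. The left side is
$$
\varphi(M)^{-3}\sum_{a,a',d}\omega(aa')\prod_i\psi_i(d_i)\cdot I\Big(\Delta_{a'},\ \bigotimes_iJ(m_i,d_i)\,\Delta_a\Big).
$$

The closures of these two cycles do not meet at the cusps. Indeed, on each of them the three coordinates are cuspidal simultaneously. The cuspidal locus is a Cartier divisor which is finite over $\Z[\zeta,1/M]$, so it is horizontal. Distinct cusps have distinct reductions, and the generic fibres are disjoint by Lemma \ref{position}.

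By the projection formula, the intersection number is that of the three divisors $J(m_i,d_i)$ pulled back to the regular model of $S_a\times S_{a'}$, which has dimension three. Away from the cusps, the moduli space of isogenies (\ref{J}) is finite and unramified over this model, and \'etale locally it is a disjoint union of Cartier divisors, flat over the base \cite{GKe}. Let $\mathcal I(a,a',d)$ be the fibre product of the three moduli spaces. It classifies $(E,P_\bullet)\in S_a$, $(E',P'_\bullet)\in S_{a'}$ and isogenies $u_i$ satisfying (\ref{J}) for $(m_i,d_i,P_i,P_i')$. Once we know that it has dimension zero, the intersection number is given by its length.

Let $Q$ be the degree form of $(u_1,u_2,u_3)$. Modulo $M$, the degree of a homomorphism is its determinant on $M$-torsion with respect to the Weil pairings. Since $u_1+u_2$ takes $P_1$ to $-ad_2P_2'$ and $P_2$ to $ad_1P_1'$, and similarly for the other pairs, we find
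\begin{equation}\label{cross}
b_k\equiv aa'd_id_j\pmod M.
\end{equation}
So $Q$ is nondegenerate and lies in $\Xi$, and $\mathcal I(a,a',d)$ has dimension zero. From (\ref{cross}) and $\omega^2=\psi_1\psi_2\psi_3$ we get
$$
\xi(Q)=\omega(aa')\prod_i\psi_i(d_i).
$$

Conversely, take a point of $\cZ(Q)$ with $Q\in\Xi$ of diagonal $Mm$. On $M$-torsion each $u_i$ has determinant zero, and each $u_i+u_j$ is invertible. Hence the kernels of the $u_i$ are three pairwise complementary lines in $E[M]$, and their images are three pairwise complementary lines in $E'[M]$. Generators $P_i$ of the kernels with sum zero exist \'etale locally, and are unique up to a common unit. The same holds for generators $P_i'$ of the images. These choices determine $a$, $a'$ and $d$.

It follows that the part of $\coprod\mathcal I(a,a',d)$ with form $Q$ is finite \'etale of degree $\varphi(M)^2$ over $\cZ(Q)\otimes\Z[\zeta,1/M]$. It therefore has degree $\varphi(M)^3$ over $\cZ(Q)$, which has no points above $M$. This proves (\ref{goal}).
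\end{proof}

\section{The cohomology of the ordinary locus}\label{ordinary}

Fix a prime $v\mid M$. The moduli problem $(E,\mu_M\hookrightarrow E)$, with its cusps, is represented by a smooth curve over $\Z_v$. The generic fibre of its $v$-adic completion $\mathfrak W$ is $W_0$. Division by $\mu_v$ defines a finite flat map $\phi:\mathfrak W\to\mathfrak W$ of degree $v$ which lifts the absolute Frobenius. On $W_0$ the correspondence $T_v$ is the transpose of the graph of $\phi$. Thus $T_v^*$ is the trace map $\phi_*$.

We also write $\phi$ for the product $\phi_1\cdots\phi_d$ of the partial Frobenius lifts on $\mathfrak W^d$.

\begin{Prop}\label{frobenius}
Let $\sigma\in G_v$ be any lift of Frobenius. For all $d,h\ge1$ one has $\sigma=\phi_*$ on
$$
H^*(\bar W_0^d,\Z/p^h(d))[\phi_*^{-1}].
$$
\end{Prop}

\begin{proof}
Let $\mathcal W$ be the geometric special fibre of $\mathfrak W^d$. By \cite{Ber94}, the cohomology of $\bar W_0^d$ is that of the complex of nearby cycles $R\Psi$ on $\mathcal W$, and this complex agrees with the algebraic one. If $v\ne p$ we obtain the cohomology of $\mathcal W$ itself. There $\sigma=(\phi^*)^{-1}$ before twisting, and $\phi_*\phi^*=v^d$, which proves the claim.

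Let $v=p$, and put $\mathcal M^j_h=R^j\Psi\,\Z/p^h(j)$. This sheaf vanishes for $j>d$. It is the direct limit of the corresponding sheaves for the finite extensions $K/\Q_p$. Let $\pi$ be a uniformizer of $K$. We use two results of Bloch and Kato \cite[Theorem 1.4, (4.3) and Corollary 6.1.1]{BK} about the sheaf for $K$.
\begin{enumerate}
\item It is generated locally by symbols of invertible functions on the generic fibre.
\item Let $\mathrm{Fil}^m$, for $m\geq1$, be generated by the symbols whose first entry is $1$ modulo $\pi^m$. Let $x_1,\dots,x_d$ be local units such that the $dx_i/x_i$ form a basis of $\Omega^1$. Then $\mathrm{Fil}^m/\mathrm{Fil}^{m+1}$ is generated by symbols $\{1+\pi^mg,\dots\}$ whose other $j-1$ entries are among $x_1,\dots,x_d,\pi$.
\end{enumerate}
Statement (b) is their surjection from $\Omega^{j-1}\oplus\Omega^{j-2}$. We choose $x_i$ to be pulled back from the $i$-th factor.

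We first show that for $j\le d$ a power of $\phi_*$ kills $\mathrm{Fil}^1$. As $j-1<d$, a generator in (b) omits some $x_i$ from its last $j-1$ entries. Those entries are fixed by $\phi_i^*$. By the projection formula, $\phi_{i*}$ replaces the first entry by its norm along $\phi_i$. That norm is $1+\pi^m\mathrm{Tr}(g)$ modulo $\pi^{2m}$, and $\mathrm{Tr}(g)$ is divisible by $\pi$, because $\phi_i$ is purely inseparable on the special fibre. So $\phi_{i*}$ takes the generator into $\mathrm{Fil}^{m+1}$. The operators $\phi_{i*}$ commute, and $\mathrm{Fil}^m=0$ for large $m$. Descending induction on $m$ proves the assertion.

The maps $\sigma$ and $\phi$ induce the same automorphism of the \'etale site of $\mathcal W$, since they differ by the absolute Frobenius. So $\delta=\sigma^{-1}\phi_*$ acts on the sheaves $\mathcal M_h^j$, compatibly with the spectral sequence which computes the cohomology of $\bar W_0^d$. Constants become divisible in the limit over $K$. Hence, by (a), $\mathcal M^j_h$ is generated by symbols $z=\{g_1,\dots,g_j\}$ of integral units. Since $\phi^*\sigma g\equiv g^p$ modulo the maximal ideal, $\phi^*\sigma z-p^jz$ comes from $\mathrm{Fil}^1$ for some $K$. Applying $\delta$, and using $\phi_*\phi^*=p^d$, we get
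$$
p^j(\delta-p^{d-j})=0\quad\text{on }\mathcal M_h^j[\delta^{-1}],\qquad j\le d.
$$
This holds for every $h$. By (a) the reduction maps between the sheaves for different $h$ are surjective in every degree. So the connecting maps vanish, and $p^j:\mathcal M_h^j\to\mathcal M_{h+j}^j$ is injective. The displayed identity for $h+j$ now gives $\delta=p^{d-j}$ on $\mathcal M_h^j[\delta^{-1}]$.

Thus $\mathcal M_h^j[\delta^{-1}]=0$ for $j\neq d$, and $\delta=1$ on $\mathcal M_h^d[\delta^{-1}]$. Cohomology commutes with direct limits, and inverting $\delta$ is the same as inverting $\phi_*$. So the group in the proposition is $H^{*-d}(\mathcal W,\mathcal M^d_h[\delta^{-1}])$, and $\delta=1$ on it.
\end{proof}

\section{Local symbols above $Np$}\label{bad}

Fix $v\mid M$. For $h\ge1$ put
$$
\cH_h^j=H^j(\bar C,\co^\dagger/p^h)[(U_v^*)^{-1}].
$$
This is a discrete $G_v$-module with a commuting action of $\Hecke$, defined by pull-back and trace along the finite flat correspondences.

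\begin{Lem}\label{polynomial}
Let $\sigma\in G_v$ lift Frobenius. There is a polynomial $\Psi\in\Hecke[Z]$ such that $\Psi(\sigma)$ kills every $\cH_h^j$, the polynomial $\lambda(\Psi)\in\co[Z]$ is nonzero, and each of its roots is an eigenvalue of $\sigma$ on $V/V_v^+$.
\end{Lem}

\begin{proof}
The operator $U_v^r$ takes $C$ into $C(T_v^rW)$. By Lemma \ref{position}(a), the cohomology of $\bar C_0$ is the direct limit of the cohomology of these sets. So restriction from $C$ to $C_0$ becomes an isomorphism after inverting $U_v^*$, and we may work with $C_0$.

The set $C_0$ is the union of the three closed sets $C^{(k)}\cong W_0^2\times X$ in which the $k$-th coordinate is unrestricted. Any two of them meet in $W_0^3$. This gives exact sequences
$$
H^{j-1}(\bar W_0^3)^{\oplus2}\to H^j(\bar C_0)\to\bigoplus_kH^j(\bar C^{(k)}),
$$
compatible with $G_v$ and $\Hecke$. Put $\eta=(\omega\chi)^{-1}(\sigma)$. By Proposition \ref{frobenius}, after inverting $U_v^*$ the first term is killed by $\Psi_0(\sigma)$, where $\Psi_0=Z-\eta U_v$.

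Since $X$ is smooth and proper with free cohomology, $H^*(\bar C^{(k)})=H^*(\bar W_0^2)\otimes H^*(\bar X)$. The operator $\tau_k^*$ takes $H^*(\bar X,\co)$ into a lattice in a sum of copies of $\rho_k(-1)$. Let $r_k,r_k'$ be the eigenvalues of $\rho_k(\sigma)$. By Proposition \ref{frobenius} again, after inverting $U_v^*$ the $k$-th summand is killed by $\Psi_k(\sigma)$, where
$$
\Psi_k=\tau_k\,(Z-\eta r_kU_{v,i}U_{v,j})(Z-\eta r_k'U_{v,i}U_{v,j}).
$$
Take $\Psi=\Psi_0\Psi_1\Psi_2\Psi_3$. The roots of $\lambda(\Psi)$ are the eigenvalues of $\sigma$ on those graded pieces of $V$ in which at least two factors are the unramified quotients with eigenvalues $a_v(f_i)$. These pieces occur in $V/V_v^+$.
\end{proof}

\begin{Prop}\label{vanishing}
There is $\theta_v\in\Hecke$ with $\lambda(\theta_v)\ne0$ such that
$$
\lim_{r\to\infty}\langle A,U_v^r\theta_vB\rangle_v=0,
$$
uniformly for $B$ as in (\ref{AB}).
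\end{Prop}

\begin{proof}
We first choose a lift $\sigma$ of Frobenius which has no eigenvalue in common on $\bE_v^+\oplus L(1)$ and on $V/V_v^+$. For $v\ne p$ the eigenvalues on the first module are $1$ and $v$. Any lift will do, by regularity and self-duality. For $v=p$, the characters in $V_p^+$ and $L(1)$ have positive Hodge--Tate weight, and those in $V/V_p^+$ do not. Their ratios have infinite order on inertia, so a general lift separates them, and separates the trivial character from the character of negative weight. The characters of weight zero in $V/V_p^+$ take $\sigma$ to $a_p(f_i)a_p(f_j)/a_p(f_k)$ times a root of unity. This number has complex absolute value $\sqrt p$, so it is not $1$.

Let $\Phi\in\co[Z]$ be the characteristic polynomial of $\sigma$ on $\bE_v^+\oplus L(1)$. Let $\theta\in\Hecke$ be its resultant with the polynomial $\Psi$ of Lemma \ref{polynomial}. Then $\lambda(\theta)\ne0$, and $\theta$ lies in the ideal $(\Phi,\Psi)$ of $\Hecke[Z]$. Consequently $\theta^*$ kills both the kernel and the cokernel of $\Phi(\sigma)$ on every $\cH_h^j$.

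Let $y$ be the class of Lemma \ref{integral}. By Lemma \ref{position}(b) we may restrict it to $C$. Consider its image $y_h$ in the abutment of the spectral sequence
$$
H^a(\Q_v,\cH_h^j)\Longrightarrow H^{a+j}(C,\co^\dagger/p^h)[(U_v^*)^{-1}].
$$
The image of $y_h$ in $H^0(\Q_v,\cH^4_h)$ is zero. Its image in $H^1(\Q_v,\cH_h^3)$ comes from $\bE_\co^+$. Since $\Phi(\sigma)$ kills $\bE_\co^+$, the composite of $\bE_\co^+\to\cH_h^3$ with $\theta^*$ is zero. Therefore $\theta^*y_h$ comes from $H^2(\Q_v,\cH_h^2)$. By local duality this last group is the module of coinvariants of $\cH_h^2(-1)$. It is a quotient of the cokernel of $\sigma-\chi(\sigma)$, hence of that of $\Phi(\sigma)$, and so it too is killed by $\theta^*$.

Put $\theta_v=\theta^2$. We have shown that $\theta_v^*y_h=0$. In other words, for each $h$ and all large $r$, the class $(U_v^r\theta_v)^*(y|_C)$ vanishes in $H^4(C,\co^\dagger/p^h)$. Every $B$ has coefficients in $\co$ and is supported in $C$, by Lemma \ref{position}(c). So for such $r$,
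$$
\int_{U_v^r\theta_vB}y\equiv\int_B(U_v^r\theta_v)^*(y|_C)\equiv0\pmod{p^h}.
$$
Now apply Lemma \ref{integral}(b).
\end{proof}

\section{Proofs of the main results}\label{fin}

\subsection{Weight two}

\begin{proof}[Proof of Theorem \ref{A}]
Let $\varepsilon\in\Hecke$ be a nonzero multiple of $e_f$, and put $\Theta=\tau\varepsilon U_N\prod_{v\mid M}\theta_v$. Then $\lambda(\tau\Theta)\ne0$. For a tuple $r=(r_v)_{v\mid M}$ put $U^r=\prod_vU_v^{r_v}$ and $B_r=U^r\Theta w\Delta$. The height depends only on Abel--Jacobi classes, and transposed correspondences are adjoint for it. Since $e_fw\Delta=w\Delta_f$, we get
$$
\langle A,B_r\rangle_F=\lambda(\tau\Theta U^r)\,\langle\Delta_f,w\Delta_f\rangle_F.
$$
Hecke correspondences are finite flat on the model over $\Z[\zeta,1/M]$, so the projection formula gives $I(A,B_r)=I(\Delta,\tau B_r)$. By (\ref{goodprime}) and Proposition \ref{intersection},
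$$
2\lambda(\tau\Theta U^r)\,\langle\Delta_f,w\Delta_f\rangle_F=\mathbf a(U_M\tau\Theta U^rG)+2\sum_{v\mid M}\langle A,B_r\rangle_v.
$$
Fix $h$. By Proposition \ref{vanishing}, the last sum lies in $p^h\co$ as soon as all the $r_v$ are large. Fix such $r_\ell$ for $\ell\mid N$, take $r_p=j!$, and let $j\to\infty$. Then $\lambda(U^r)$ tends to a unit $u\in\co^\times$. The operator $U_M\Theta$ is divisible by $\varepsilon U_N^2$. So by Proposition \ref{depletion}, the first term on the right tends to $u\lambda(\tau\Theta)\,a_M\cE_N\cL_1$. Thus
$$
\lambda(\tau\Theta)\big(2\langle\Delta_f,w\Delta_f\rangle_F-a_M\cE_N\cL_1\big)\in p^h\co.
$$
As $h$ is arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{D}]
Apply Theorem \ref{A} with $M=Np$ and $\omega=1$. Here $\cE_N=8^\nu$ and $a_M=(-1)^\nu\alpha_1\alpha_2\alpha_3$. Let $D^\circ\subset X_0(M)^3$ be the curve classifying an elliptic curve with three pairwise complementary cyclic subgroups of order $M$. Both $X\to X_0(M)$ and $\coprod S_a\to D^\circ$ have degree $\varphi(M)/2$. Hence
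$$
\langle\Delta_f,w\Delta_f\rangle_F=(\varphi(M)/2)^{2-3}\,[F:\Q]\,\langle D_f^\circ,wD_f^\circ\rangle_\Q=2\langle D_f^\circ,wD_f^\circ\rangle_\Q.
$$
At each prime dividing $M$, the locus of three distinct lines is the locus of all triples, minus the three loci where two given lines agree, plus twice the locus where all three agree. At $\ell\mid N$ only the last term has a component which is new in every factor. So we may replace $D^\circ$ by $2^\nu D'$, where $D'$ is diagonal at $N$. The Atkin--Lehner involution at $N$ fixes $D'$.

Let $\pi_1,\pi_2:X_0(Np)\to X_0(N)$ be the forgetful map and the quotient map, and put $t_i=\alpha_i+\beta_i$. On the $g$-component, the images of $D'$ under $\pi_1\times\pi_1\times\pi_1$, $\pi_2\times\pi_1\times\pi_1$, $\pi_2\times\pi_2\times\pi_1$ and $\pi_2\times\pi_2\times\pi_2$ are $D_g$ multiplied by
$$
p^3-p,\qquad(p^2-p)t_1,\qquad(p-1)(t_1t_2-t_3),\qquad t_1t_2t_3-\sum t_i^2+2(p+1)
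$$
respectively, as one sees from the same inclusion and exclusion. Expanding, we find that $\bigotimes_i(\pi_2-\alpha_i^{-1}\pi_1)_*$ takes the $g$-component of $D'$ to $cD_g$, where
$$
c=\alpha_1\alpha_2\alpha_3\Big(1-\frac{\beta_1\beta_2\beta_3}{p^2}\Big)\prod_k\Big(1-\frac{\beta_i\beta_j\alpha_k}{p^2}\Big).
$$
The $f_i$-eigenspace is the image of the $g_i$-eigenspace under $\pi_1^*-\alpha_i^{-1}\pi_2^*$. The adjoint of this map, for the pairing twisted by the Atkin--Lehner involution at $p$, is $(\pi_2-\alpha_i^{-1}\pi_1)_*$. The composite of the two is the scalar
$$
c_i=t_i-2(p+1)\alpha_i^{-1}+t_i\alpha_i^{-2}=\alpha_i(1-\alpha_i^{-2})(1-p\alpha_i^{-2}).
$$
Therefore $\langle D'_f,wD'_f\rangle_\Q=c^2(c_1c_2c_3)^{-1}\langle D_g,D_g\rangle_\Q$. Substituting in Theorem \ref{A} gives the result.
\end{proof}

\subsection{Families}\label{families}

We now let $n$ vary, choose the roots of unity compatibly, and mark the level with a subscript. Let $\mathcal T_n$ be the ordinary part of $H^1(\bar X_n,\co(1))$ for the push-forward action of the Hecke operators. Let $\mathcal T=\varprojlim\mathcal T_n$ along the forgetful maps $\pi$. We use the following results of Hida and Ohta \cite{Oht}. The $\Lambda$-module $\mathcal T$ is finite free and recovers $\mathcal T_n$ by specialization. Near a regular point, the $\bff_i$-part of $\mathcal T\otimes_\Lambda\mathbb I_i$ is a direct summand of rank two, which interpolates the representations $\rho_i^*(1)$ together with their ordinary filtrations. The pairings
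$$
\sum_{d\in\Gamma/\Gamma^{p^{n-1}}}\big(y,\ wT_p^n\langle d\rangle^{-1}y'\big)\,[d],
$$
where $(\ ,\ )$ is Poincar\'e duality, define a perfect $\Lambda$-valued pairing on $\mathcal T$ for which the Hecke operators are self-adjoint. Let $\bV$ be the tensor product over $R$ of the three summands, twisted by $\omega(-1)$. Give it the product of the three pairings, with the sign of the K\"unneth formula.

We recall the construction of $\bz$ from \cite{DR17,DR22}. Diamond operators at $N$ act trivially on $\bV$, and we ignore them. Then $\pi w_{n+1}=w_n\pi'$, where $\pi'$ divides by the subgroup of order $p$ of $\langle P\rangle$. Moreover $\pi'_*\Delta_{n+1,a}=U_p^t\Delta_{n,a}$. Indeed, the lifts of $(P_1,P_2,P_3)$ to level $n+1$ with a given Weil pairing form a torsor under $\mathfrak{sl}_2(\mathbf F_p)$, which is the space of binary quadratic forms. Such a form is determined freely by its values on three pairwise independent vectors, and these values index the $p^3$ terms of $U_p^t$.

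Let $\Delta_n'=\sum\omega(a)\Delta_{n,a}$, where $a$ runs over the subgroup $(\Z/N)^\times\times\mu_{p-1}$ of $(\Z/Np^n)^\times$. The ordinary projector kills $H^0$ and $H^2$ of $\bar X_n$. So the classes
$$
U_p^{-n}e^\ord\AJ(w\Delta_n')\in H^1(F_n,\mathcal T_n^{\otimes3}(-1))
$$
are defined, and by the above they are compatible. Project them to the torsion-free quotient on which $(\Z/N)^\times\times\mu_{p-1}$ acts through $\psi_i$ in the $i$-th factor. By (\ref{galois}), $\Gal(F_n/\Q)$ then acts on them through $\omega^{-1}$, where $\omega(c)=\langle c^{1/2}\rangle$ for $c\in\Gamma$. The coefficient modules have no invariants over $F_n$, by purity. So after twisting by $\omega$ the classes descend uniquely to $\Q$. Their limit gives $\bz\in H^1(G_{\Q,S},\bV)$. At a regular point $x'$ of weight $(2,2,2)$ and level $Np^n$, (\ref{galois}) shows that
\begin{equation}\label{specialization}
\bz_{x'}=a_p^{-n}p^{1-n}\AJ(w\Delta_f).
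\end{equation}

\begin{proof}[Proof of Theorem \ref{B}]
The ring $\cR$ is reduced, and is finite flat over $\Lambda^{\hat\otimes3}$. So the points $x'$ of weight $(2,2,2)$ with all three characters nontrivial are Zariski dense in its spectrum. Those in a small enough Zariski neighbourhood of $x$ are regular. By (\ref{notate}), $H^1(\Q_p,\bV/\bV_p^+)$ is free near $x$ and commutes with specialization. The image of $\bz$ in it vanishes at all the points $x'$, by (\ref{specialization}). Hence $\bz$ is a Selmer class.

The height $\fh(\bz,\bz)$ is defined on a neighbourhood of $x$. At a point $x'$ of level $M=Np^n$, the pairing on $\bV$ specializes to $p^{3(n-1)}a_p^n(\ ,w\ )$. By (\ref{specialization}),
$$
\fh(\bz,\bz)(x')=\frac{p^{3(n-1)}a_p^n}{a_p^{2n}p^{2(n-1)}\varphi(M)}\langle w\Delta_f,\Delta_f\rangle_F
=\frac{\langle\Delta_f,w\Delta_f\rangle_F}{a_p^n\,\varphi(Np)}.
$$
Since $a_M=a_Na_p^n$, Theorem \ref{A} shows that the two sides of Theorem \ref{B} agree at $x'$. By density they agree in $R$.
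\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
By regularity, the part of the ordinary forms of tame level $N$ on which the Hecke operators prime to $Np$ act as on $g_i$ is spanned by the stabilizations of $g_i$. So by Theorem \ref{HYthm}, the $p$-adic $L$-function of $g_1\times g_2\times g_3$ is, up to a unit, a linear combination with constant coefficients of the functions $\cL(s)$ attached to the various stabilizations. Each of these vanishes at $s=0$, by Proposition \ref{depletion}. If the combination has a simple zero, then $\cL_1(x)\ne0$ for one of them. Theorem \ref{B} gives $\fh(\bz_x,\bz_x)\ne0$. So $\bz_x$ is a nonzero Selmer class, and in balanced weight the Selmer group is $H^1_f(\Q,V)$.
\end{proof}

\begin{thebibliography}{Nek95}

\bibitem[Ber93]{Ber93} V.~Berkovich. \'Etale cohomology for non-Archimedean analytic spaces. \emph{Publ. Math. IH\'ES} 78, 1993.

\bibitem[Ber94]{Ber94} V.~Berkovich. Vanishing cycles for formal schemes. \emph{Invent. Math.} 115, 1994.

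\bibitem[BSV22]{BSV} M.~Bertolini, M.~A.~Seveso and R.~Venerucci. Reciprocity laws for balanced diagonal classes. \emph{Ast\'erisque} 434, 2022.

\bibitem[BK86]{BK} S.~Bloch and K.~Kato. $p$-adic \'etale cohomology. \emph{Publ. Math. IH\'ES} 63, 1986.

\bibitem[BP21]{BP} G.~Boxer and V.~Pilloni. Higher Coleman theory. Preprint, 2021.

\bibitem[BN26]{BN} K.~B\"uy\"ukboduk and P.~Neamti. A proof of $p$-adic Gross--Zagier theorem via BDP formula. arXiv:2604.13854.

\bibitem[BS25]{BS} K.~B\"uy\"ukboduk and R.~Sakamoto. On the Artin formalism for triple product $p$-adic $L$-functions. arXiv:2501.06541.

\bibitem[Buz03]{Buz} K.~Buzzard. Analytic continuation of overconvergent eigenforms. \emph{J. Amer. Math. Soc.} 16, 2003.

\bibitem[CE98]{CE} R.~Coleman and B.~Edixhoven. On the semi-simplicity of the $U_p$-operator on modular forms. \emph{Math. Ann.} 310, 1998.

\bibitem[DR14]{DR14} H.~Darmon and V.~Rotger. Diagonal cycles and Euler systems I. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 47, 2014.

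\bibitem[DR17]{DR17} H.~Darmon and V.~Rotger. Diagonal cycles and Euler systems II. \emph{J. Amer. Math. Soc.} 30, 2017.

\bibitem[DR22]{DR22} H.~Darmon and V.~Rotger. $p$-adic families of diagonal cycles. \emph{Ast\'erisque} 434, 2022.

\bibitem[Dis17]{Dis17} D.~Disegni. The $p$-adic Gross--Zagier formula on Shimura curves. \emph{Compos. Math.} 153, 2017.

\bibitem[Dis22]{Dis22} D.~Disegni. The universal $p$-adic Gross--Zagier formula. \emph{Invent. Math.} 230, 2022.

\bibitem[Dis23]{Dis23} D.~Disegni. The $p$-adic Gross--Zagier formula on Shimura curves, II: nonsplit primes. \emph{J. Inst. Math. Jussieu} 22, 2023.

\bibitem[DL24]{DL} D.~Disegni and Y.~Liu. A $p$-adic arithmetic inner product formula. \emph{Invent. Math.} 236, 2024.

\bibitem[DZ24]{DZ} D.~Disegni and W.~Zhang. Gan--Gross--Prasad cycles and derivatives of $p$-adic $L$-functions. arXiv:2410.08401.

\bibitem[Far10]{Far} L.~Fargues. La filtration de Harder--Narasimhan des sch\'emas en groupes finis et plats. \emph{J. Reine Angew. Math.} 645, 2010.

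\bibitem[GKe93]{GKe} B.~Gross and K.~Keating. On the intersection of modular correspondences. \emph{Invent. Math.} 112, 1993.

\bibitem[GKu92]{GKu} B.~Gross and S.~Kudla. Heights and the central critical values of triple product $L$-functions. \emph{Compos. Math.} 81, 1992.

\bibitem[GS95]{GS} B.~Gross and C.~Schoen. The modified diagonal cycle on the triple product of a pointed curve. \emph{Ann. Inst. Fourier} 45, 1995.

\bibitem[How05]{How} B.~Howard. The Iwasawa theoretic Gross--Zagier theorem. \emph{Compos. Math.} 141, 2005. arXiv:1202.6349.

\bibitem[HY19]{HY} M.-L.~Hsieh and S.~Yamana. Four-variable $p$-adic triple product $L$-functions and the trivial zero conjecture. arXiv:1906.10474.

\bibitem[Kat99]{Kat} H.~Katsurada. An explicit formula for Siegel series. \emph{Amer. J. Math.} 121, 1999.

\bibitem[Kud97]{Kud} S.~Kudla. Central derivatives of Eisenstein series and height pairings. \emph{Ann. of Math.} 146, 1997.

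\bibitem[MW86]{MW} B.~Mazur and A.~Wiles. On $p$-adic analytic families of Galois representations. \emph{Compos. Math.} 59, 1986.

\bibitem[Nek93]{Nek93} J.~Nekov\'a\v r. On $p$-adic height pairings. In \emph{S\'eminaire de Th\'eorie des Nombres, Paris, 1990--91}, Progr. Math. 108, 1993.

\bibitem[Nek95]{Nek95} J.~Nekov\'a\v r. On the $p$-adic height of Heegner cycles. \emph{Math. Ann.} 302, 1995.

\bibitem[NN16]{NN} J.~Nekov\'a\v r and W.~Nizio\l. Syntomic cohomology and $p$-adic regulators for varieties over $p$-adic fields. \emph{Algebra Number Theory} 10, 2016.

\bibitem[Oht95]{Oht} M.~Ohta. On the $p$-adic Eichler--Shimura isomorphism for $\Lambda$-adic cusp forms. \emph{J. Reine Angew. Math.} 463, 1995.

\bibitem[PR87]{PR} B.~Perrin-Riou. Points de Heegner et d\'eriv\'ees de fonctions $L$ $p$-adiques. \emph{Invent. Math.} 89, 1987.

\bibitem[RW07]{RW} M.~Rapoport and T.~Wedhorn. The connection to Eisenstein series. In \emph{ARGOS seminar on intersections of modular correspondences}, Ast\'erisque 312, 2007.

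\bibitem[YZZ]{YZZ} X.~Yuan, S.-W.~Zhang and W.~Zhang. Triple product $L$-series and Gross--Kudla--Schoen cycles. Preprint.

\end{thebibliography}

\end{document}
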